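\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem*{teoA}{Theorem A}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\step}[2]{\medskip\noindent\emph{Step} #1: \emph{#2}.}

\title{Universality of the freezing transition\\ for non-Gaussian multiplicative chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
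\maketitle

\begin{abstract}
We study multiplicative chaos on $\R^d$ generated by independent rescaled copies of a stationary random field with finite range of dependence. Apart from moment and regularity conditions, the law of the field is arbitrary. We construct the critical measure, both as a derivative martingale and by a deterministic renormalization. Outside the lattice case we show that its mass has the tail $|A|/t$, with a constant that does not depend on the model, that the renormalized low temperature measures converge to stable measures directed by the critical one, and that the centered maximum of the field converges to a randomly shifted Gumbel law. The results apply to compound Poisson and infinitely divisible cascades, and a lattice version gives the law of the largest covering number in random coverings.
\end{abstract}

\section{Introduction}

Random measures built by multiplying independent weights at finer and finer scales go back to Mandelbrot's models of turbulence \cite{M74}. Their mathematical theory was founded by Kahane and Peyri\`ere \cite{KP} for cascades on a tree, and by Kahane \cite{K85} for lognormal weights in Euclidean space. The first setting allows general weights but lacks translation invariance, and the second is stationary but Gaussian. Models with both features include the compound Poisson cascades of Barral and Mandelbrot \cite{BM}, the infinitely divisible cascades of Bacry and Muzy \cite{BaMu}, and the L\'evy chaos of Rhodes, Sohier and Vargas \cite{RSV}.

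These constructions degenerate at a critical temperature. Carpentier and Le Doussal \cite{CLD} predicted that the behavior at and below this temperature is common to logarithmically correlated energy landscapes. In present terms, their \emph{freezing} scenario says that a critical measure exists, that its mass has a tail of order $1/t$, and that this one measure governs all the low temperature Gibbs measures as well as the maximum of the field.

On trees the scenario is a theorem for general weights. The derivative martingale was studied by Biggins and Kyprianou \cite{BK}, the deterministic renormalization by A\"id\'ekon and Shi \cite{AS}, the tail by Buraczewski \cite{Bu} and Madaule \cite{Ma16}, the extreme value by A\"id\'ekon \cite{A}, and the low temperature phase in \cite{We,BRV,Ma17}. In Euclidean space it is a theorem for Gaussian fields. Duplantier, Rhodes, Sheffield and Vargas \cite{DRSV1,DRSV2} constructed the critical measure; see also \cite{JSW}. Barral, Kupiainen, Nikula, Saksman and Webb \cite{BKNSW} found its tail in the exactly scale invariant case, bounded its modulus of continuity, and noted that the freezing scenario suggests a universal tail. Wong \cite{Wo} extended the tail asymptotics to general Gaussian kernels. The maximum was treated in \cite{Ma15,BDZ,DRZ} and the low temperature phase in \cite{MRV}.

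Much less is known when there is neither a tree nor a Gaussian field. Critical measures or limit laws for extremes have been obtained for particular models, among them Brownian local times and cover times \cite{J,DeRZ}, circular ensembles \cite{PZ} and random multiplicative functions \cite{HKK}. As observed in \cite{HKK}, there are few constructions of critical chaos for fields that are not asymptotically Gaussian. For L\'evy chaos the existence of a critical measure was conjectured in \cite{RSV}, and subcritical tails for infinitely divisible cascades were found by Barral and Jin \cite{BJ}.

In this paper we prove the freezing scenario in every dimension for stationary cascades whose weights have finite range of dependence, under moment and regularity conditions; see Theorems \ref{t:crit}--\ref{t:freeze}. The weights may be discontinuous and need not be log-infinitely divisible. To our knowledge these results are new already for compound Poisson cascades on the line. The Gaussian proofs rely on comparison inequalities, the Cameron--Martin formula or exact scaling, none of which is available in this generality. Nor can one simply pass to a tree, since the corridors needed to make neighboring cubes independent remove a fixed proportion of space at every scale.

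\subsection{Definitions and notation}

Fix $d\ge1$ and a scale ratio $\rho>1$. Let $(Y(x))_{x\in\R^d}$ be a jointly measurable, stationary, real random field. All suprema and infima over the space variable are essential ones. Set
\[
\omega(r)=\sup_{|x|\le r}|Y(x)-Y(0)|.
\]
We assume throughout that the following hold for some $\delta,\eta>0$.
\begin{itemize}
\item[(H1)] The restrictions of $Y$ to two sets at distance at least $1$ are independent.
\item[(H2)] $\E\sup_{|x|\le1}e^{-(1+\delta)Y(x)}<\infty$, and $\sup_{|x|\le1}|Y(x)|$ has moments of all orders.
\item[(H3)] $\E(1\wedge\omega(r))\le Cr^\eta$ for $r\le1$.
\item[(H4)] $\rho^d\,\E e^{-Y(0)}=1$ and $\E\,Y(0)e^{-Y(0)}=0$.
\end{itemize}
Write $\sigma^2=\rho^d\,\E Y(0)^2e^{-Y(0)}\in(0,\infty)$ and $\kappa=\sqrt{2/(\pi\sigma^2)}$. Let $Y_0,Y_1,\dots$ be independent copies of $Y$, let $\F_n=\sigma(Y_0,\dots,Y_{n-1})$, and define
\[
V_n(x)=\sum_{j=0}^{n-1}Y_j(\rho^jx),\qquad
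W_n(\dd x)=\rho^{dn}e^{-V_n(x)}\,\dd x,\qquad D_n(\dd x)=V_n(x)\,W_n(\dd x).
\]

Condition (H4) places the critical inverse temperature at $1$. Given a stationary field $X$, put $\varphi(\beta)=d\log\rho+\log\E e^{\beta X(0)}$. If $\beta_c>0$ solves $\beta_c\varphi'(\beta_c)=\varphi(\beta_c)$, then
\begin{equation}\label{e:XY}
Y=\varphi(\beta_c)-\beta_cX
\end{equation}
satisfies (H4), and the maxima of $X_n(x)=\sum_{j<n}X^{(j)}(\rho^jx)$, for independent copies $X^{(j)}$ of $X$, are the minima of $V_n$.

The cascade is \emph{lattice} if $Y(0)\in y_0+a\Z$ almost surely for some $y_0\in\R$ and $a>0$, and \emph{arithmetic} if this holds with $y_0=0$. Cubes are closed and parallel to the axes. A function is Riemann integrable if it is bounded, compactly supported and continuous almost everywhere. Finally,
\[
m_n=\tfrac32\log(n+1).
\]

\subsection{Main results}

The first theorem constructs the critical measure. It also extends to our setting the modulus of continuity and the dimension found in \cite{BKNSW}.

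\begin{teo}\label{t:crit}
Almost surely, $D_n$ converges vaguely to a positive Radon measure $\mu$ with full support. If $\mu^{(j)}$ is the measure built in the same way from $Y_j,Y_{j+1},\dots$, then
\begin{equation}\label{e:star}
\mu(\dd x)=e^{-V_j(x)}\mu^{(j)}(\rho^j\dd x),\qquad j\ge0.
\end{equation}
For each cube $K$ and $\gamma<1/2$, almost surely,
\[
\sup_{x\in K,\ 0<r<1/2}\ (\log 1/r)^{\gamma}\,\mu(B(x,r))<\infty.
\]
Moreover, $\mu$ is almost surely carried by a set of Hausdorff dimension $0$.
\end{teo}

The tail of the mass is universal, including its constant.

\begin{teo}\label{t:tail}
If the cascade is not arithmetic, then for every Riemann integrable $g\ge0$,
\[
\lim_{t\to\infty}t\,\PP\bigl(\mu(g)>t\bigr)=\int g(x)\,\dd x.
\]
\end{teo}

The next two theorems describe the critical temperature and all lower ones.

\begin{teo}\label{t:SH}
For every bounded Borel function $g$ with compact support, $\sqrt n\,W_n(g)\to\kappa\,\mu(g)$ in probability.
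\end{teo}

\begin{teo}\label{t:freeze}
Suppose that the cascade is not lattice. There are constants $c_\beta\in(0,\infty)$, $1<\beta\le\infty$, with the following properties.
\begin{itemize}
\item[(1)] For $1<\beta<\infty$ and every Riemann integrable $g\ge0$,
\[
\lim_{n\to\infty}\E\exp\Bigl(-n^{3\beta/2}\rho^{dn}\int g(x)e^{-\beta V_n(x)}\,\dd x\Bigr)
=\E\exp\Bigl(-c_\beta\int g^{1/\beta}\,\dd\mu\Bigr).
\]
\item[(2)] For every cube $K$ and Riemann integrable $f\colon K\to\R$,
\[
\lim_{n\to\infty}\PP\Bigl(\inf_K\,(V_n-f)\ge m_n\Bigr)=\E\exp\Bigl(-c_\infty\int_Ke^{f}\,\dd\mu\Bigr).
\]
\end{itemize}
If instead $Y(0)\in y_0+a\Z$ with $a$ maximal, there is $c_\infty\in(0,\infty)$ such that for every cube $K$,
\begin{equation}\label{e:lattice}
\lim_{n\to\infty}\ \sup_{v\in ny_0+a\Z}\Bigl|\PP\Bigl(\inf_KV_n>v\Bigr)-\E\exp\bigl(-c_\infty e^{v-m_n}\mu(K)\bigr)\Bigr|=0.
\end{equation}
\end{teo}

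\begin{rem}
In the notation of \eqref{e:XY}, part (2) says that
\[
\beta_c\Bigl(\sup_KX_n-n\varphi'(\beta_c)\Bigr)+\tfrac32\log n\ \longrightarrow\ G+\log\bigl(c_\infty\mu(K)\bigr)
\]
in law, where $G$ is an independent standard Gumbel variable. The limit in (1) is the Laplace functional of a $1/\beta$-stable measure with control measure proportional to $\mu$. Hence the Gibbs measure proportional to $\one_Ke^{-\beta V_n}\dd x$ converges in law to a purely atomic measure. Its weights are Poisson--Dirichlet with parameter $1/\beta$, and its atoms are sampled from the normalized restriction of $\mu$ to $K$.
\end{rem}

Theorem \ref{t:crit} is proved in Section \ref{s:crit}, Theorem \ref{t:tail} in Section \ref{s:tail}, and Theorems \ref{t:SH} and \ref{t:freeze} in Section \ref{s:ren}. Section \ref{s:ex} contains examples, and the random walk estimates are proved in the Appendix.

\section{The critical measure}\label{s:crit}

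We follow the strategy of \cite{BK,DRSV1}: truncate the derivative martingale at a barrier, and look at the field from a point sampled according to it. The subtrees attached to a spine are replaced by annuli around this point.

\subsection{The Peyri\`ere measure}

Let $\Q$ be the probability under which the $Y_j$ are independent, each with its law weighted by $\rho^de^{-Y(0)}$. We write $\Q[F]$ for expectations, and similarly for other measures. By (H2) and (H4), $S_n=V_n(0)$ is under $\Q$ a centered random walk whose steps have variance $\sigma^2$ and moments of all orders. For $\F_n$-measurable $F\ge0$,
\begin{equation}\label{e:mto}
\E F=\rho^{-dn}\,\Q[e^{S_n}F].
\end{equation}

\begin{lemma}\label{l:ind}
Consider $\Q$, or any finite measure obtained from $\Q$ by changing only the law of the path $S$. For each $j$, the family $(Y_i(y):i\ge j,\ |y|\ge1)$ is independent of $(\F_j,S)$ and has the same law as under $\PP$.
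\end{lemma}

\begin{proof}
Under $\PP$ this follows from (H1). The conditional law of the fields given $S$ is the same under all the measures in question.
\end{proof}

Let $\omega_i$ be the function $\omega$ associated with $Y_i$, and put
\[
\zeta_i=\sum_{l\ge0}(l+1)^2\omega_i(\rho^{-l}),\qquad \Delta_j=\sum_{i<j}\frac{\zeta_i}{(j-i)^2}.
\]
Since $\omega(r)\le(1\wedge\omega(r))(1+\omega(1))$ for $r\le1$, H\"older's inequality shows that each $L^p(\Q)$ norm of $\omega_i(r)$ is $O(r^{c})$ for some $c=c(p)>0$. Thus $\zeta_i$ has moments of all orders under $\Q$. With
\[
B_j=\{|y|<\rho^{1-j}\},\qquad A_j=B_j\setminus B_{j+1},
\]
we have
\begin{equation}\label{e:dist}
\sup_{B_j}|V_j-S_j|\le\Delta_j.
\end{equation}
On $A_j$, the first $j$ layers are therefore controlled by \eqref{e:dist} and all the others by Lemma \ref{l:ind}.

For $b\ge0$ let $\cE_n(b)=\{\min_{i\le n}S_i\ge-b\}$. Let $h(b)$ be the expected number of strict descending ladder epochs $t\ge0$ with $S_t\ge-b$, multiplied by the mean size of a ladder step. Thus $h(0)$ is this mean, and $h(b)\sim b$ as $b\to\infty$. Write $\psi(s)=se^{-s^2/2}\one_{\{s\ge0\}}$. We use the following classical facts.

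\begin{teoA}
Let $S$ be a centered random walk with variance $\sigma^2\in(0,\infty)$, and let $b\ge0$.
\begin{itemize}
\item[(1)] $h(b)=\Q[h(b+S_1);\cE_1(b)]$, and $\sqrt n\,\Q(\cE_n(b))\to\kappa h(b)$. For all $n\ge1$,
\[
\Q(\cE_n(b))\le\frac{C(1+b)}{\sqrt n},\qquad \sup_y\Q(y\le S_n\le y+1)\le\frac C{\sqrt n}.
\]
\item[(2)] Given $\cE_n(b)$, the variable $S_n/(\sigma\sqrt n)$ converges in law to the density $\psi$.
\item[(3)] If the walk is not lattice, then for each bounded interval $I$, uniformly in $y$,
\[
\sigma\sqrt n\,\Q\bigl(S_n\in y+I\mid\cE_n(b)\bigr)-|I|\,\psi\bigl(y/(\sigma\sqrt n)\bigr)\to0.
\]
If the steps lie in $y_0+a\Z$ with $a$ maximal, the same holds for the events $\{S_n=y\}$, $y\in ny_0+a\Z$, with $a$ in place of $|I|$.
\end{itemize}
\end{teoA}

See \cite{Ko} and \cite[Section 2]{AS} for (1), \cite{Bo} for (2), and \cite{Ca} for (3). The last two references treat walks conditioned to stay strictly positive; the form above follows by splitting the path at the last time of its minimum.

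Let $\bQ_b$ be the measure of mass $h(b)$ whose density with respect to $\Q$ on $\F_n$ is $h(b+S_n)\one_{\cE_n(b)}$. It differs from $\Q$ only through the law of $S$. These measures increase with $b$, and we call their limit $\bQ$.

Put $\ell(i)=2\log(1+i)$. For $0<\theta<1/6$ define
\begin{align*}
\cC_n(b)&=\{S_i\ge-b-\ell(i)\text{ for }i\le n\},\\
\cG_{k,n}&=\{S_i\ge i^\theta\text{ for }k\le i\le n\}\cap\{\zeta_i\le(i\vee k)^{\theta/2}\text{ for }i<n\}.
\end{align*}
Unless stated otherwise $\theta=1/7$, so that $3\theta-1/2=-1/14$.

\begin{lemma}\label{l:walk}
For $1\le k\le n$,
\[
\Q(\cC_n(b))\le\frac{C(1+b)}{\sqrt n},\qquad
\Q(\cC_n(b)\setminus\cG_{k,n})\le\frac{C_{b,\theta}\,k^{3\theta-1/2}}{\sqrt n},\qquad
\bQ_b(\cG_{k,\infty}^c)\le C_{b,\theta}\,k^{3\theta-1/2}.
\]
The same statements hold for the walk $-S$.
\end{lemma}

The proof is in the Appendix. We shall often combine such bounds by \emph{splitting in three}: if an event constrains an initial piece of the walk, a final piece read backwards, and places the endpoint in a unit interval, then its probability is at most the product of the probabilities for the two pieces times $C/\sqrt{n'}$, where $n'$ is the length of the middle piece.

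\subsection{A barrier for the whole field}

The next lemma replaces the first moment bound for particles on a tree. It passes from a single point to a whole ball at the cost of a constant factor. Fix $n$ and put $a_i=m_n-m_{n-i}$ for $0\le i\le n$. This barrier is taken from \cite{Ro,Mal}. Note that $a_i\ge0$ and $a_t-a_{t-i}\le\ell(i)$.

\begin{lemma}\label{l:cell}
There is a bounded function $\epsilon$ on $[0,\infty)$, tending to $0$ at infinity, such that the following holds for $1\le j\le n$, $b,J\ge0$ and $s\in\R$. The probability that the set of $|y|\le\rho^{-j}$ satisfying
\[
V_i(y)\ge a_i-b\ \text{ for }i<j,\qquad V_j(y)\le a_j+s,\qquad |V_j(y)-V_j(0)|\ge J
\]
has positive measure is at most
\[
\epsilon(J)\,\rho^{-dj}j^{-3/2}e^{a_j+s}(1+b)(1+|b+s|).
\]
\end{lemma}

\begin{proof}
Call $l\in\{1,\dots,j\}$ bad if $l=1$ or $\omega_{j-l}(\rho^{-l})>l^{-2}$. Suppose that the event occurs and that the largest bad index is $k$. Put $t=j-k$ and
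\[
U=\sum_{l=1}^k\ \inf_{|y|\le\rho^{-l}}Y_{j-l}(y),\qquad \Omega=\sum_{l=1}^k\omega_{j-l}(\rho^{-l}).
\]
The first $t$ layers differ in total by less than $1$ from their values at the origin. Hence $\Omega\ge J-1$ and
\begin{equation}\label{e:cell}
S_i\ge a_i-b-1\ \text{ for }i\le t,\qquad S_t\le a_j+s+1-U.
\end{equation}
Splitting in three and using Lemma \ref{l:walk} for the last piece, we get for $y\ge0$
\[
\Q\bigl(S_i\ge a_i-b-1\text{ for }i\le t,\ S_t-a_t+b+1\in[y,y+1]\bigr)\le\frac{C(1+b)(1+y)}{(t+1)^{3/2}}.
\]
The last $k$ layers are independent of $\F_t$. By \eqref{e:mto}, the conditional probability of \eqref{e:cell} given these layers is thus at most
\[
C\rho^{-dt}(t+1)^{-3/2}(1+b)(1+|b+s|)(k+U_-)\,e^{a_j+s-U},
\]
where $U_-=\max(-U,0)$. Since $j\le k(t+1)$, the claimed bound holds with
\[
\epsilon(J)=C\sum_{k\ge1}k^{3/2}\rho^{dk}\,\E\bigl[(k+U_-)e^{-U};\ k\text{ is bad},\ \Omega\ge J-1\bigr],
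\]
where the terms do not depend on $j$.

By dominated convergence it remains to show that $\epsilon(0)<\infty$. Let $w_l=\sup_{|y|\le\rho^{-l}}e^{-Y(y)}$. Then $w_l-e^{-Y(0)}\le w_l(1\wedge\omega(\rho^{-l}))$, so (H2)--(H4) and H\"older's inequality give $\rho^d\,\E w_l\le1+Ce^{-cl}$. The product of these numbers converges. Bound $U_-$ by the sum of the negative parts of the $k$ terms of $U$. The expectation becomes a sum of products over layers. In each product at most one factor carries a logarithm of $w_l$, and that factor is bounded by (H2). For $k\ge2$ the factor with $l=k$ contains the indicator of an event of probability at most $Ck^2\rho^{-\eta k}$, so it is exponentially small by H\"older's inequality. Hence the series converges.
\end{proof}

\begin{cor}\label{c:barrier}
For a cube $K$ let $\cB_n(b)=\{\inf_KV_i\ge a_i-b\text{ for all }i\le n\}$. Then
\[
\PP(\cB_n(b)^c)\le C_K(1+b)e^{-b}.
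\]
The same bound holds for $\PP(\inf_n\inf_KV_n<-b)$.
\end{cor}

\begin{proof}
Consider the first $j$ at which the inequality fails, and cover $K$ by $C\rho^{dj}$ balls of radius $\rho^{-j}$. Apply Lemma \ref{l:cell} with $s=-b$ and $J=0$, and note that $\sum_{j=1}^n j^{-3/2}e^{a_j}$ is bounded in $n$. The last claim follows because $a_i\ge0$.
\end{proof}

\subsection{Proof of Theorem \ref{t:crit}}

Define
\[
W_n^b(\dd x)=\one_{\{\min_{i\le n}V_i(x)\ge-b\}}W_n(\dd x),\qquad D_n^b(\dd x)=h(b+V_n(x))\,W_n^b(\dd x).
\]
By Theorem A(1), $D_n^b$ is a martingale of positive measures, so it converges vaguely to a measure $\mu^b$. Let $T_x$ denote the translation that replaces each $Y_j$ by $Y_j(\cdot+\rho^jx)$. By stationarity,
\begin{equation}\label{e:palmn}
\E\int F(x,T_xY)\,D_n^b(\dd x)=\int\bQ_b[F(x,Y)]\,\dd x
\end{equation}
whenever $F\ge0$ depends only on $x$ and the first $n$ layers.

Since $h(b+v)e^{-v}\le C_be^{-v/2}$ for $v\ge-b$, \eqref{e:dist} gives, on $\cG_{k,j}$ with $j\ge k$,
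\begin{equation}\label{e:epsj}
D_j^b(B_j)\le C_be^{-(S_j-\Delta_j)/2}\le\varepsilon_j:=C_b\exp(-j^\theta/2+j^{\theta/2}).
\end{equation}
By Lemma \ref{l:ind}, for $j\le n$ the conditional mean of $D_n^b(A_j)$ under $\bQ_b$ given $(\F_j,S)$ is $D_j^b(A_j)$. Write $B_k=A_k\cup\dots\cup A_{n-1}\cup B_n$. It follows that $\bQ_b[D_n^b(B_k);\cG_{k,n}]\le h(b)\sum_{j\ge k}\varepsilon_j$, and Lemma \ref{l:walk} yields, for every $\theta<1/6$,
\begin{equation}\label{e:small}
\sup_{n\ge k}\bQ_b\bigl(D_n^b(B_k)>1/k\bigr)\le C_{b,\theta}\,k^{3\theta-1/2}.
\end{equation}
For a bounded set $A$, the conditional mean of $D_n^b(A\setminus B_k)$ given $(\F_k,S)$ is $D_k^b(A\setminus B_k)<\infty$. So $(D_n^b(A))_n$ is tight under $\bQ_b$. By \eqref{e:palmn},
\[
\E[D_n^b(A);D_n^b(A)>t]\le|A|\,\bQ_b(D_n^b(A-A)>t)
\]
for every cube $A$, which proves uniform integrability. Consequently $D_n^b(g)=\E[\mu^b(g)\mid\F_n]\to\mu^b(g)$ for every bounded Borel $g$ with compact support. By a monotone class argument, \eqref{e:palmn} holds for $\mu^b$ and all measurable $F\ge0$.

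Fix a cube $K$. By Corollary \ref{c:barrier}, almost surely there is $b$ with $W_n^b=W_n$ on a neighborhood of $K$ for all $n$. As $\E W_n^b(K)=|K|\,\Q(\cE_n(b))\to0$, the martingale $W_n(K)$ tends to $0$. For each $\varepsilon>0$ we have $|h(b+v)-v|\le\varepsilon h(b+v)+C_{b,\varepsilon}$ when $v\ge-b$. Hence $D_n$ converges to $\mu=\lim_{b\uparrow\infty}\mu^b$, both vaguely and on each fixed $g$ as above, and $\mu=\mu^b$ on $K$ for all large $b$. In particular,
\begin{equation}\label{e:palm}
\E\int F(x,T_xY)\,\mu(\dd x)=\int\bQ[F(x,Y)]\,\dd x.
\end{equation}
Thus every translation invariant property that holds $\PP$-almost surely also holds $\bQ$-almost everywhere. We also record that, for $t\ge2$,
\begin{equation}\label{e:crude}
\PP(\mu(K)>t)\le C_K\,t^{-1}\log t,
\end{equation}
by Corollary \ref{c:barrier} with $b=\log t$ and the identity $\E\mu^b(K)=h(b)|K|$.

Equation \eqref{e:star} follows by conditioning on $\F_j$ and using $W_n\to0$. An open unit cube has positive mass with positive probability. If $A$ is open and nonempty, then $\rho^jA$ contains, as $j\to\infty$, arbitrarily many such cubes at mutual distance at least $1$. Their $\mu^{(j)}$-masses are independent, so \eqref{e:star} gives $\mu(A)>0$ almost surely.

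For the modulus of continuity, note that \eqref{e:small} holds for $\mu^b(B_k)$ by Fatou's lemma. Suppose that some ball of diameter $\rho^{-k}$ centered in $K$ has $\mu^b$-mass above $k^{-\gamma}$. Then each of its points $x$ satisfies $\mu^b(x+B_k)>1/k$. By Markov's inequality and \eqref{e:palmn}, this has probability at most $Ck^{\gamma+3\theta-1/2}$. Choose $\theta$ so that the exponent is negative. As in \cite{BKNSW}, the Borel--Cantelli lemma along $k=i^q$ with $q$ large, together with monotonicity in the radius, gives the claim. In particular $\mu$ has no atoms.

Finally, for an open orthant $O$ set $\xi_j'=\mu^{(j)}(O\cap\{1<|y|<\rho\})$. By \eqref{e:star} and \eqref{e:dist},
\begin{equation}\label{e:lower}
\mu(O\cap A_j)\ge e^{-S_j-\Delta_j}\xi_j'.
\end{equation}
Take an integer $j_0$ with $\rho^{j_0}\ge\rho+1$. The variables $\xi'_j$, for $j$ a multiple of $j_0$, use each layer on sets at distance at least $1$ from each other and from the origin. Given $S$, they are therefore i.i.d.\ and positive, with a fixed law. So $\bQ_b$-almost everywhere, for all large $k$ some $j\in[k,2k]$ has $\xi_j'$ at least its median. Also $\Delta_j=o(j)$ by Lemma \ref{l:walk}, and $S_j=o(j)$ because $\bQ_b(S_j>j^{2/3})\le C\sqrt j\,\Q(S_j>j^{2/3})^{1/2}$ is summable. Hence $\mu(B_k)\ge e^{-o(k)}$. By \eqref{e:palm}, $\mu$ has local dimension $0$ at $\mu$-almost every point, and the set of such points has Hausdorff dimension $0$. \qed

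\section{Tail probabilities}\label{s:tail}

The proof in \cite{BKNSW} derives a Poisson equation from exact scaling. Here we instead look at the measure from the time at which $S$ attains its minimum. Related decompositions are used in \cite{Ma16} for branching random walks and in \cite{Wo} for Gaussian fields. The depth of the minimum is a renewal process, and the mass seen from the minimum is a convergent perturbation of it, as in the nonlinear renewal theory of \cite{LS}.

By monotonicity it is enough to prove Theorem \ref{t:tail} when $g$ is constant on the cubes of a grid. Put $\phi(s)=e^{-s}\one_{\{s>0\}}$ and $g_x=g(x+\cdot)$. By \eqref{e:palm},
\begin{equation}\label{e:tail1}
e^u\,\PP(\mu(g)>e^u)=\int g(x)\,\bQ\bigl[\phi(\log\mu(g_x)-u)\bigr]\,\dd x.
\end{equation}
Fix $x$ in the interior of a grid cube on which $g>0$. There are an orthant $O$, and constants $c_g>0$ and $C_g\ge\rho$ not depending on $x$, such that
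\begin{equation}\label{e:orth}
c_g\one_{O\cap B(0,c_g)}\le g_x\le C_g\one_{B(0,C_g)}.
\end{equation}

A \emph{block} is a copy of $(Y_0,\dots,Y_{\tau-1})$ under $\Q$, where $\tau=\min\{i:S_i<0\}$. We claim that $\bQ$ is the sum over $r\ge0$ of the measures describing $r$ independent blocks followed by a sequence distributed according to $\bQ_0$. Indeed, keep only the paths whose $r$th ladder point is at least $-b$, and restrict the sum to $\F_n$. Write $\underline S_n=\min_{i\le n}S_i$. On $\cE_n(b)$, the terms in which the $r$ blocks end by time $n$ have total density $h(S_n-\underline S_n)$. By the definition of $h$, the others have total density $h(b+S_n)-h(S_n-\underline S_n)$. Together they give $\bQ_b$, which proves the claim.

Let $\PP^*$ be the law of the following sequence $(Y_i)_{i\in\Z}$. The part $i\ge0$ has law $\bQ_0/h(0)$, and the negative indices are filled with independent blocks, the $r$th of which occupies $-\tau_r\le i<-\tau_{r-1}$, where $\tau_0=0$. Extend $S$ to $\Z$ with $S_0=0$. Then $H_r=S_{-\tau_r}$ is a renewal process with mean step $h(0)$. It is nonarithmetic because $S$ is, and $S_i\ge H_r$ throughout the $r$th block. The claim reads
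\begin{equation}\label{e:tail2}
\bQ\bigl[\phi(\log\mu(g_x)-u)\bigr]=h(0)\,\E^*\sum_{r\ge0}\phi(H_r+\log Z_r-u),
\end{equation}
where, by \eqref{e:star},
\[
Z_r=e^{-H_r}\mu^{(-\tau_r)}(g_x)=\int g(x+\rho^{-\tau_r}y)\exp\Bigl(-\sum_{i=1}^{\tau_r}\bigl(Y_{-i}(\rho^{-i}y)-Y_{-i}(0)\bigr)\Bigr)\mu^{(0)}(\dd y).
\]

\begin{lemma}\label{l:Z}
Under $\PP^*$, the sequence $\log Z_r$ converges almost surely, and $L^*=\sup_r|\log Z_r|$ has moments of all orders, bounded uniformly in $x$.
\end{lemma}

\begin{proof}
Define $A_j$ and $\Delta_j$ for all $j\in\Z$, the sum in $\Delta_j$ now running over all integers $i<j$. Let $\xi_j=\mu^{(j)}(\{1<|y|<C_g\})$. By Lemma \ref{l:ind}, given $S$, the restriction of $\mu^{(j)}$ to $\{|y|>1\}$ has its law under $\PP$. In particular the spheres separating the annuli carry no mass, and by \eqref{e:crude} the variable $\log_+\xi_j$ has a fixed conditional law with moments of all orders.

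For $j>-\tau_r$, the annulus $A_j$ contributes at most $C_ge^{-S_j+\Delta_j}\xi_j$ to $Z_r$. The region outside these annuli contributes at most $C_ge^{-H_r}\xi_{-\tau_r}$. Therefore
\[
Z_r\le C_gZ^*,\qquad Z^*=\sum_{j\in\Z}e^{-S_j+\Delta_j}\xi_j.
\]
Give the index $j$ the rank $1+j$ if $j\ge0$, and the rank $r$ if it lies in the $r$th block. Let $\chi_r$ be the logarithm of the number of indices of rank $r$, plus the maximum of $\zeta_j+\log_+\xi_j$ over these indices. For a block we have
\[
\Q(\tau>t)\le Ct^{-1/2},\qquad \Q\Bigl(\max_{i<\tau}\zeta_i>t\Bigr)\le\Q(\tau>t^{q})+t^{q}\,\Q(\zeta_0>t)
\]
for every $q$, and likewise for $\log_+\xi_j$. For $j\ge0$, the Cauchy--Schwarz inequality gives $\PP^*(\zeta_j>t)\le C\sqrt{1+j}\,\Q(\zeta_0>t)^{1/2}$. Hence $\PP^*(\chi_r>t)\le C_p\sqrt r\,t^{-p}$ for every $p$. It follows that for every small $\varepsilon>0$ the variable $\Gamma=1+\sup_r\chi_rr^{-\varepsilon}$ has moments of all orders. Ranks of consecutive indices differ by at most $1$, so $\Delta_j\le C\Gamma r^\varepsilon$ when $j$ has rank $r$.

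By Lemma \ref{l:walk} and the exponential lower deviation bound for $H_r$, there is a random $k_0\ge1$ with $\PP^*(k_0>k)\le Ck^{-1/14}$ such that $S_j\ge r^{1/7}/2$ for all $j$ of rank $r\ge k_0$. Also $S_j\ge0$ for all $j$. Thus
\[
Z^*\le\sum_{r\ge1}\exp\bigl(C\Gamma r^\varepsilon-\tfrac12r^{1/7}\one_{\{r\ge k_0\}}\bigr),\qquad
\log Z^*\le C(\Gamma k_0^\varepsilon+\Gamma^C).
\]
As $\varepsilon$ is arbitrary, $\log_+Z^*$ has moments of all orders.

For the lower bound, \eqref{e:orth} and the argument for \eqref{e:lower} give $Z_r\ge c_ge^{-S_j-\Delta_j}\xi_j'$ for all $r$ and all $j\ge0$ with $\rho^{1-j}<c_g$. Choose the first such multiple $j$ of $j_0$ for which $\xi_j'$ is at least its median. This index has a geometric tail, and the $L^p(\PP^*)$ norms of $S_j+\Delta_j$ grow polynomially in $j$. So the moment bound for $L^*$ follows.

Finally, on each annulus the integrand in $Z_r$ converges uniformly as $r\to\infty$, since $\sum_i\zeta_{-i}i^{-2}<\infty$. The bounds in terms of $Z^*$ allow us to sum over the annuli, and the lower bound shows that the limit is positive.
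\end{proof}

\begin{proof}[Proof of Theorem \ref{t:tail}]
Let $N(y)=\#\{r:y\le H_r<y+1\}$. Its moments are bounded uniformly in $y$. Since $\phi(s)\le e^{-|s|}$, the sum in \eqref{e:tail2} is at most
\[
C\sum_{m\in\Z}N(u+m)\,e^{-(|m|-L^*)_+}.
\]
By H\"older's inequality and Lemma \ref{l:Z}, this is bounded in $L^2(\PP^*)$ uniformly in $u$ and $x$.

For $\varepsilon\in(0,1)$, let $\phi^+(s)$ and $\phi^-(s)$ be the supremum and infimum of $\phi$ on $[s-\varepsilon,s+\varepsilon]$. On the event $\{\sup_{r\ge r_0}|\log Z_r-\log Z_{r_0}|\le\varepsilon\}$, the part $r\ge r_0$ of the sum lies between the two sums
\[
\sum_{r\ge r_0}\phi^\pm(H_r+\log Z_{r_0}-u).
\]
These obey the same $L^2$ bound. Hence the complementary event contributes an amount that tends to $0$ as $r_0\to\infty$, uniformly in $u$. The sequence $(H_r-H_{r_0})_{r\ge r_0}$ is independent of $(H_{r_0},Z_{r_0})$. By the key renewal theorem the means of the two sums tend to $h(0)^{-1}\int\phi^\pm$ as $u\to\infty$. The terms $r<r_0$ tend to $0$.

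Letting $r_0\to\infty$ and then $\varepsilon\to0$, we find that \eqref{e:tail2} tends to $\int\phi=1$. Dominated convergence in \eqref{e:tail1} completes the proof.
\end{proof}

\section{Renormalization at and below the critical temperature}\label{s:ren}

\subsection{Outline of the proof}

We cut a cube into cells of size comparable to $\rho^{-n}$ and give each cell a charge $q_z$, so that the quantity of interest is $\E e^{-\sum q_z}$. At low temperature the charged cells come in microscopic clusters. We count each cluster through its first cell, a device from extreme value theory \cite{OB}, and replace the charges one at a time by conditional means given $\F_k$. The errors resemble those of the Chen--Stein method \cite{AGG}. They are small because, seen from a charged cell, the annuli at intermediate scales carry almost no charge. What remains is a first moment, which converges to a multiple of $D_k^b$. For the critical renormalization on trees, a reduction to conditional first moments appears in \cite{BoM}.

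\subsection{Tools for the proof}

\begin{lemma}\label{l:swap}
Let $q_z\in[0,\infty]$ be random variables and $\cT_z$ events, indexed by a finite ordered set. Write $q(\mathcal A)=\sum_{z\in\mathcal A}q_z$, and let $\F$ be a $\sigma$-algebra. Suppose that for each $z$ the set $\{z'<z\}$ is partitioned into deterministic sets $\mathcal N_z,\mathcal M_z,\mathcal R_z$ such that, given $\F$, the triple $(q_z,\cT_z,q(\mathcal N_z))$ is independent of $q(\mathcal R_z)$. Put
\[
p_z=(1-e^{-q_z})\one_{\cT_z},\qquad \lambda_z=\E[p_ze^{-q(\mathcal N_z)}\mid\F].
\]
Then $\E\bigl|\E[e^{-\sum q_z}\mid\F]-e^{-\sum\lambda_z}\bigr|\le E_0+E_1+E_2$, where
\begin{gather*}
E_0=\E\Bigl[1\wedge\sum_z(1\wedge q_z)\one_{\cT_z^c}\Bigr],\qquad
E_1=\sum_z\E\bigl[\lambda_z^2+\lambda_z\bigl(1\wedge q(\mathcal N_z\cup\mathcal M_z)\bigr)\bigr],\\
E_2=\sum_z\E\bigl[p_z\bigl(1\wedge q(\mathcal M_z)\bigr)\bigr].
\end{gather*}
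\end{lemma}

\begin{proof}
With $u_z=\exp(-\sum_{z'<z}q_{z'})$ and $v_z=\exp(-\sum_{z'>z}\lambda_{z'})$ we have
\[
e^{-\sum q_z}-e^{-\sum\lambda_z}=\sum_zv_z\bigl[u_z(1-e^{-\lambda_z})-u_z(1-e^{-q_z})\bigr].
\]
Replacing $1-e^{-q_z}$ by $p_z$ costs at most $E_0$ in $L^1$, since $\sum_zu_z(1-e^{-q_z})\le1$. Replacing $u_z(1-e^{-\lambda_z})$ by $\lambda_ze^{-q(\mathcal R_z)}$ costs at most $E_1$. Replacing $u_zp_z$ by $p_ze^{-q(\mathcal N_z)-q(\mathcal R_z)}$ costs at most $E_2$. Each resulting bracket has conditional mean $0$, and $v_z$ is $\F$-measurable.
\end{proof}

We apply the lemma with $\F=\F_k$ and the following cells. Let $K$ be a cube, and take the grid of mesh $d^{-1/2}\rho^{-n}$ through its lowest corner. For a grid point $z\in K$ let
\[
I_z=K\cap\bigl(z+d^{-1/2}\rho^{-n}[0,1)^d\bigr),
\]
and order the points lexicographically. Let $\mathcal R_z=\{z'<z:|z'-z|>\rho^{1/2-k}\}$. The set $\mathcal N_z$ will be empty or lie within $O(\rho^{-n})$ of $z$. For large $n$, the independence assumption then follows from (H1), and the cells indexed by $\mathcal N_z\cup\mathcal M_z\cup\{z\}$ lie in $x+B_k$ for each $x\in I_z$.

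We also need to control both ends of the walk. Put $n_1=\lfloor n/2\rfloor$ and $n_2=n-n_1$. Hats refer to the reversed layers $\widehat Y_i=Y_{n-1-i}$ and the walk $\widehat S_i=S_{n-i}-S_n$, whose steps are $-\widehat Y_i(0)$. Thus $\widehat\bQ_L$ is the analogue of $\bQ_L$ for this walk. Given $b,L,R\ge0$ and $v_n=O(\log n)$, let
\begin{equation}\label{e:T}
\cT=\cE_{n_1}(b)\cap\widehat\cE_{n_2}(L)\cap\{|S_n-v_n|\le R\}.
\end{equation}
Let $\cT'\supset\cT$ be defined in the same way with $\widehat\cC_{n_2}(L)$ in place of $\widehat\cE_{n_2}(L)$.

\begin{lemma}\label{l:two}
Fix $k,l,p\ge1$. For large $n$, with $C$ depending only on $b,L,R$ and the cascade,
\begin{gather}
\Q(\cT\mid\F_k)\le Cn^{-3/2}h(b+S_k)\one_{\cE_k(b)},\label{e:two1}\\
\Q\bigl(\cT'\setminus(\cG_{k,n_1}\cap\widehat\cG_{l,n_2})\bigr)\le Cn^{-3/2}(k^{-1/14}+l^{-1/14}).\label{e:two2}
\end{gather}
Let $\Psi(s)=\Psi(s;\widehat Y_0,\dots,\widehat Y_{p-1})$ be bounded, with uniformly bounded total variation on $[-R,R]$. In the nonlattice case, almost surely and in $L^1(\Q)$,
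\begin{equation}\label{e:two3}
n^{3/2}\,\Q[\Psi(S_n-v_n)\one_{\cT}\mid\F_k]\to c_0\,h(b+S_k)\one_{\cE_k(b)}\int_{-R}^R\widehat\bQ_L[\Psi(s)]\,\dd s,
\end{equation}
where $c_0>0$ depends only on $\sigma$. In the lattice case, if $S_n-v_n$ lies in a fixed coset of $a\Z$, the same holds with $\dd s$ replaced by $a$ times counting measure on that coset.
\end{lemma}

This lemma is also proved in the Appendix.

\subsection{The critical temperature}

\begin{proof}[Proof of Theorem \ref{t:SH}]
We may assume that $g\ge0$ is supported in $K$. Fix $b$ and use Lemma \ref{l:swap} with $q_z=\sqrt n\,W_n^b(g\one_{I_z})$, $\mathcal N_z=\emptyset$ and $\cT_z$ the whole space, so that $E_0=0$.

By Theorem A(1), $\lambda_z\le\E[q_z\mid\F_k]\le CD_k^b(I_z)$ for $n\ge2k$, and $\sum_z\E[q_z\mid\F_k]\to\kappa D_k^b(g)$ in $L^1$. The density of $D_k^b$ is bounded, so \eqref{e:palmn} gives
\[
\limsup_nE_1\le C\,\bQ_b[1\wedge D_k^b(B_k)].
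\]
This tends to $0$ as $k\to\infty$ by \eqref{e:small}. Both $E_2$ and $\sum_z\E(q_z-p_z)$ are at most
\[
C\sqrt n\,\Q\bigl[1\wedge\sqrt n\,W_n^b(B_k);\cE_n(b)\bigr].
\]
By Lemma \ref{l:ind} and Theorem A(1), the conditional mean of $\sqrt n\,W_n^b(A_j)$ given $(\F_j,S)$ is at most $C\sqrt{n/(n-j+1)}\,D_j^b(B_j)\le C\sqrt{j+1}\,D_j^b(B_j)$. The same bound with $j=n$ holds for the inner ball $B_n$. By \eqref{e:epsj} and Lemma \ref{l:walk}, the last display is therefore at most $C(k^{-1/14}+\sum_{j\ge k}\sqrt{j+1}\,\varepsilon_j)$.

Set $U_n=e^{-\sqrt nW_n^b(g)}$ and $U=e^{-\kappa\mu^b(g)}$. We have shown that $\lim_k\limsup_n\E|\E[U_n\mid\F_k]-U|=0$, so $U_n\to U$ weakly in $L^2$. Applying this to $2g$ gives $\E U_n^2\to\E U^2$, and hence $U_n\to U$ in $L^2$. Finally let $b\to\infty$ and use Corollary \ref{c:barrier}.
\end{proof}

\subsection{Low temperatures and the minimum}

\begin{proof}[Proof of Theorem \ref{t:freeze}]
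Fix a cube $K$ and a Riemann integrable $f\colon K\to\R$. For $\beta<\infty$ let
\[
q_z=\rho^{dn}\int_{I_z}e^{\beta(m_n+f(x)-V_n(x))}\,\dd x.
\]
For $\beta=\infty$ let $q_z=\infty$ if $\inf_{I_z}(V_n-f)<m_n$, and $q_z=0$ otherwise. In the nonlattice case we shall prove that
\begin{equation}\label{e:goal}
\E e^{-\sum q_z}\to\E\exp\Bigl(-c_\beta\int_Ke^f\,\dd\mu\Bigr).
\end{equation}
This is (2), and it is (1) for $g=e^{\beta f}\one_K$. For general $g$ supported in $K$, apply it to $g+\varepsilon\one_K$ and to $\varepsilon\one_K$, and let $\varepsilon\to0$.

\step{1}{An a priori bound}
With $\beta'=\beta\wedge2>1$,
\begin{equation}\label{e:q}
1\wedge q_z\le1\wedge\exp\Bigl(\beta'\bigl(m_n+\sup f-\inf_{I_z}V_n\bigr)\Bigr).
\end{equation}
By Lemma \ref{l:cell} with $j=n$,
\begin{equation}\label{e:count}
\E\Bigl[\#\bigl\{z:\inf_{I_z}V_n<m_n+s\bigr\};\cB_n(b)\Bigr]\le C_K(1+b)(1+|b+s|)e^s.
\end{equation}
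Take $f\equiv-y$ and $b=y\ge0$, and sum over $s\in-y+\Z$. Together with Corollary \ref{c:barrier} this gives
\begin{equation}\label{e:apriori}
\E\Bigl[1\wedge\sum_zq_z\Bigr]\le C_Ke^{-y/2}\qquad\text{when }f\equiv-y.
\end{equation}
The bound is trivial for $y<0$ and for $n=0$.

\step{2}{Truncation}
Let $\cT_z$ be the event \eqref{e:T} for the path $(V_i(z))_{i\le n}$, with $v_n=m_n+f(z)$. Given $\varepsilon>0$, we claim that $\limsup_nE_0\le3\varepsilon$ if first $b$, then $R$ and then $L$ are chosen large enough.

Choose $b$ with $\PP(\cB_n(b)^c)\le\varepsilon$ and work on $\cB_n(b)$. As $\omega(r)\to0$ almost surely, the inequalities $V_i\ge a_i-b$ then also hold at the grid points. So for large $R$, the condition $|V_n(z)-v_n|\le R$ can fail only because $V_n(z)>v_n+R$. In that case either $\inf_{I_z}V_n\ge v_n+R/2$, or $V_n(z)-\inf_{I_z}V_n>R/2$. By \eqref{e:q} and \eqref{e:count}, the expected sum of $1\wedge q_z$ over cells of the first kind is bounded by the tail of a convergent series. For cells of the second kind, Lemma \ref{l:cell} gives the full series multiplied by $\epsilon(R/2)$. Both are small for large $R$.

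If $|V_n(z)-v_n|\le R$, the barrier implies the event $\cT'$ at $z$ with $L'=b+R+\|f\|_\infty$ in place of $L$. If $\cT_z$ still fails, the reversed walk is below $-L$ at some time $i$, and necessarily $\ell(i)>L-L'$. Thus $\widehat\cG_{l,n_2}$ fails for an $l$ that tends to infinity with $L$. By \eqref{e:mto} and \eqref{e:two2}, the expected number of such cells is at most $Cl^{-1/14}$, with $C$ independent of $L$. This proves the claim.

From now on constants may depend on $b,R,L,K,f$.

\step{3}{The intermediate annuli}
Let $\mathcal N_z=\{z'<z:|z'-z|\le(\rho^l+1)\rho^{-n}\}$, where $l$ is a new parameter. Translate $z$ to the origin. The cells in $\mathcal M_z$ lie in the union of the annuli $A_j$, $k\le j\le n-l$. Let $\bar q_j$ be the charge of $A_j$, defined by the same formula as $q_z$ with $\sup f$ in place of $f$.

We use \eqref{e:dist} for the first $j$ layers. To the other $n-j$ layers we apply Lemma \ref{l:ind} and \eqref{e:apriori}, after rescaling by $\rho^j$. Since $m_n=m_{n-j}+a_j$, this gives
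\begin{equation}\label{e:ann}
\Q[1\wedge\bar q_j\mid\F_j,S]\le Ce^{-(S_j-\Delta_j-a_j)/2}.
\end{equation}
Write $i=j\wedge(n-j)$. On $\cT\cap\cG_{k,n_1}\cap\widehat\cG_{l,n_2}$ we have
\[
S_j-a_j\ge i^\theta-C,\qquad \Delta_j\le Ci^{\theta/2}.
\]
Indeed, $a_j\le C$ for $j\le n_1$, while for $j>n_1$ we have $S_j\ge S_n+i^\theta$ and $a_j\le m_n$. The bound on $\Delta_j$ follows from those on the $\zeta$'s. These two inequalities define an event measurable with respect to $(\F_j,S)$, so \eqref{e:ann} may be applied on it. On $\cT$ we have $e^{S_n}\le Cn^{3/2}$. Summing over the $O(\rho^{dn})$ cells and using \eqref{e:mto}, \eqref{e:two1} and \eqref{e:two2}, we obtain
\begin{equation}\label{e:E2}
E_2\le Cn^{3/2}\,\Q\Bigl[1\wedge\sum_{j=k}^{n-l}\bar q_j;\cT\Bigr]\le C(k^{-1/14}+l^{-1/14}).
\end{equation}

Let $d_k$ be the density of $D_k^b$, which is bounded. By \eqref{e:two1}, $\lambda_z\le C\rho^{-dn}d_k(z)$, so $\sum_z\E\lambda_z^2\to0$. Applying \eqref{e:apriori} to the ball $z+B_k$, conditionally on $\F_k$, we get
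\[
\limsup_nE_1\le C\,\bQ_b\bigl[1\wedge e^{-(S_k-\Delta_k)/2}\bigr]\le Ck^{-1/14}.
\]

\step{4}{The first moment}
We show that there is $c=c(R,L,l)\ge0$, not depending on $b,k,K,f$, such that
\begin{equation}\label{e:first}
\sum_z\lambda_z\to c\int_Ke^f\,\dd D_k^b\qquad\text{in }L^1(\PP).
\end{equation}
Let $x$ be an interior point of $K$ at which $f$ is continuous, and let $z=z_n(x)$ index the cell containing $x$. Translate $z$ to the origin, and put $s=S_n-v_n$ and
\[
\Theta_p(y)=\sum_{i=0}^{p-1}\bigl(\widehat Y_i(\rho^{-i-1}y)-\widehat Y_i(0)\bigr).
\]
Then $(V_n-m_n-f)(\rho^{-n}y)=s+\Theta_n(y)+o(1)$, uniformly for bounded $y$. For large $n$, the factors $1-e^{-q_z}$ and $e^{-q(\mathcal N_z)}$ are fixed functionals $\Phi_1$ and $\Phi_2$ of the restriction of this function to a fixed ball. Both take values in $[0,1]$; the first is decreasing and the second is increasing.

On $\cG_{p,n_1}\cap\widehat\cG_{p,n_2}$ we have $|\Theta_n-\Theta_p|\le C_l\sum_{i\ge p}i^{\theta/2-2}$ on that ball. Given $\alpha>0$, for large $p$ and then large $n$, the product $(1-e^{-q_z})e^{-q(\mathcal N_z)}$ therefore lies on this event between the two quantities
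\[
\Phi^\pm(s)=\Phi_1(s+\Theta_p\mp\alpha)\,\Phi_2(s+\Theta_p\pm\alpha).
\]
By monotonicity these have uniformly bounded variation in $s$, and $\int_{-R}^R(\Phi^+-\Phi^-)\,\dd s\le C\alpha$. Now
\[
\rho^{dn}\lambda_z=\rho^{dk}e^{-S_k}\,e^{f(z)}(n+1)^{3/2}\,\Q\bigl[e^s(1-e^{-q_z})e^{-q(\mathcal N_z)}\one_{\cT}\mid\F_k\bigr],
\]
and $\rho^{dk}e^{-S_k}$ is the density of $\Q$ with respect to $\PP$ on $\F_k$. By \eqref{e:two2}, the complement of $\cG_{p,n_1}\cap\widehat\cG_{p,n_2}$ contributes at most $Cp^{-1/14}$ in $L^1(\PP)$. Apply \eqref{e:two3} to $\Psi(s)=e^s\Phi^\pm(s)$, and let $p\to\infty$ and then $\alpha\to0$. By Lemma \ref{l:walk}, $\Theta_p$ converges locally uniformly to a limit $\Theta_\infty$ under $\widehat\bQ_L$. We conclude that
\[
\rho^{dn}\lambda_z-c'e^{f(x)}d_k(z)\to0\ \text{ in }L^1(\PP),\qquad
c'=c_0\int_{-R}^Re^s\,\widehat\bQ_L\bigl[(\Phi_1\Phi_2)(s+\Theta_\infty)\bigr]\,\dd s.
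\]
A jointly measurable stationary integrable field is continuous in $L^1$, so $d_k(z_n(x))\to d_k(x)$ in $L^1$. Since $\rho^{dn}\E\lambda_z$ is bounded, we may integrate over $x$. This gives \eqref{e:first} with $c=d^{d/2}c'$.

\step{5}{The constant}
Given $\varepsilon>0$, choose $b,R,L$ as in Step 2, with $b$ so large that $\mu=\mu^b$ on $K$ with probability at least $1-\varepsilon$. Then choose $l$ large and let $k\to\infty$. Lemma \ref{l:swap} and Steps 2--4 give a number $c(\varepsilon)$ such that
\[
\limsup_n\Bigl|\E e^{-\sum q_z}-\E\exp\Bigl(-c(\varepsilon)\int_Ke^f\,\dd\mu\Bigr)\Bigr|\le5\varepsilon.
\]
Taking a limit point $c_\beta\in[0,\infty]$ of $c(\varepsilon)$ as $\varepsilon\to0$ proves \eqref{e:goal}. The parameters can be chosen to serve both $(K,f)$ and $([0,1]^d,0)$. The second pair determines $c_\beta$, so it does not depend on $K$ or $f$. By \eqref{e:apriori} and the positivity of $\mu(K)$, we have $c_\beta<\infty$.

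To see that $c_\beta>0$, take $f=0$. Step 4 with $\Phi_2$ replaced by $1$ shows that, for suitable $b,R,L$, the sum $\sum_z\E p_z$ tends to some $c''>0$. Choose $k,l$ so that the right side of \eqref{e:E2} is below $c''/2$. That estimate covers entire annuli, regardless of the order of the cells, and only $C_l$ cells meet the ball inside the annuli. Hence the variable
\[
\Sigma=\sum_zp_z\,\one\Bigl\{\sum_{|z'-z|\le\rho^{-k}}(1\wedge q_{z'})\le C_l+1\Bigr\}
\]
satisfies $\liminf_n\E\Sigma\ge c''/2$. Covering $K$ by finitely many sets of diameter $\rho^{-k}$ shows that $\Sigma$ is bounded by a constant independent of $n$. If $c_\beta$ were $0$, then $\Sigma\le\sum_zq_z$ would tend to $0$ in probability, a contradiction.

\step{6}{The lattice case}
Let $v=v(n)\in ny_0+a\Z$ with $v-m_n$ bounded. Take $\beta=\infty$ and the constant function $f=v-m_n+a/2$, so that $\E e^{-\sum q_z}=\PP(\inf_KV_n>v)$. Steps 1--3 are uniform over bounded $f$ and do not use the nonlattice assumption. In Step 4 the variable $s$ lies in $a/2+a\Z$. The functions $\Theta_n$ and $\Theta_p$ take values in $a\Z$ almost everywhere, so they agree once they differ by less than $a$. We may thus take $\alpha=0$ and use the lattice form of \eqref{e:two3}. Step 5 is unchanged. This proves \eqref{e:lattice} for bounded $v-m_n$, and monotonicity in $v$ gives the uniform statement.
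\end{proof}

\section{Infinitely divisible cascades and random coverings}\label{s:ex}

Let $\Lambda$ be a homogeneous, independently scattered, infinitely divisible noise on $\R^d\times(0,1]$ with control measure $r^{-d-1}\dd y\,\dd r$, and let
\[
X_n(x)=\Lambda\bigl(\{(y,r):|y-x|<r/2,\ \rho^{-n}<r\le1\}\bigr).
\]
This is the construction of \cite{BM,BaMu}. The field $X_n$ is a sum of $n$ independent rescaled copies of $X=X_1$, which satisfies (H1). Suppose that $\beta_c$ exists, and that the L\'evy measure $\pi$ satisfies
\[
\int_{|w|>1}\bigl(|w|^p+e^{\beta w}\bigr)\,\pi(\dd w)<\infty\qquad\text{for all }p\text{ and some }\beta>\beta_c.
\]

If $d=1$, then on $[0,1/\rho]$ the field $X(x)$ is the sum of a random constant, a L\'evy process at time $x$ and a L\'evy process at time $1/\rho-x$, all independent. Doob's inequality gives (H2) and (H3). If $d\ge2$, assume also that $\int_{|w|\le1}|w|\,\pi(\dd w)<\infty$. The Gaussian part has a Lipschitz covariance and satisfies (H2) and (H3) by the Dudley and Borell inequalities. The jump part is bounded above by the sum of the positive jumps in a bounded region, and in absolute value by the sum of the absolute jumps there. Its oscillation on $B(0,r)$ is at most the sum of the absolute jumps in a region of measure $O(r)$. So (H2) and (H3) hold in this case too, and our theorems apply to \eqref{e:XY}, with the stated provisos for lattice laws. For these cascades, Theorem \ref{t:crit} gives the derivative L\'evy chaos conjectured in \cite{RSV}, as a limit along the scales $\rho^{-n}$.

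The exactly scale invariant cascades on the line have one more independent layer, coming from $r>1$. It multiplies the measure by a factor that can be absorbed into $g$ or $f$ by conditioning. For the lognormal measure of \cite{BKNSW} one has $\mu_{\sqrt2}=2^{-1/2}e^{\sqrt2X_0-1}\mu$, where $X_0$ is this layer. Theorem \ref{t:tail} and dominated convergence then give the value $1/\sqrt2$ for the tail constant of that paper, in agreement with \cite{Wo}.

Finally, take $d=1$ and $\rho=e$, and let $\Lambda$ be a Poisson process with intensity $\alpha r^{-2}\dd y\,\dd r$. Then $X_n(x)$ is the number of random intervals of length greater than $e^{-n}$ that cover $x$. For the closely related Dvoretzky covering, the possible first order growth rates of covering numbers were studied by Barral and Fan \cite{BF}. Here $\varphi(\beta)=1+\alpha(e^\beta-1)$, and \eqref{e:lattice} gives the following.

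\begin{cor}
Let $\beta_c>0$ solve $\alpha(\beta e^\beta-e^\beta+1)=1$. There is $c\in(0,\infty)$ such that, uniformly in $k\in\Z$,
\[
\PP\Bigl(\sup_{[0,1]}X_n<k\Bigr)-\E\exp\Bigl(-c\,n^{-3/2}e^{-\beta_c(k-\alpha e^{\beta_c}n)}\,\mu([0,1])\Bigr)\to0.
\]
\end{cor}

We have used the finite range of dependence and the independence of the layers throughout. The proofs do not cover weights with long range correlations, nor log-stable cascades, which fail (H2).

\appendix
\section*{Appendix: Random walk estimates}

\begin{proof}[Proof of Lemma \ref{l:walk}]
Splitting in three and using Theorem A(1) gives, for $S$ and for $-S$,
\[
\Q(\cE_j(0),\ y\le S_j\le y+1)\le C(1+y)j^{-3/2},\qquad y\ge0.
\]
On $\cC_n(b)\setminus\cE_n(b)$ let $j$ be the first time of the minimum on $[0,n]$. Then $b<-S_j\le b+\ell(j)$. Read backwards from $j$, the walk stays above its starting value, and it does so after $j$ as well. Hence
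\[
\Q(\cC_n(b)\setminus\cE_n(b))\le C(1+b)\sum_{j=1}^n\frac{(1+\ell(j))^2}{j^{3/2}(n-j+1)^{1/2}}\le\frac{C(1+b)}{\sqrt n}.
\]
This proves the first bound. Splitting in three again, now with the first bound for the initial piece, we get $\Q(\cC_i(b),\ S_i<i^\theta)\le C_{b,\theta}\,i^{2\theta-3/2}$. Since $\ell$ is subadditive, on $\cC_n(b)$ the walk restarted at time $i$ satisfies $\cC_{n-i}(b+\ell(i)+S_i)$. Therefore
\[
\Q(\cC_n(b),\ S_i<i^\theta)\le C_{b,\theta}\,i^{3\theta-3/2}(n-i+1)^{-1/2}.
\]
Restarting at time $i+1$ and using the Cauchy--Schwarz inequality, we also get
\[
\Q\bigl(\cC_n(b),\ \zeta_i>(i\vee k)^{\theta/2}\bigr)\le\frac{C_b\sqrt{i+1}}{\sqrt{n-i}}\,\Q\bigl(\zeta_0>(i\vee k)^{\theta/2}\bigr)^{1/2}\le\frac{C_{b,\theta}}{(i\vee k)^{3}\sqrt{n-i}}.
\]
Summing over $i$ proves the second bound. For $A\in\F_m$, Theorem A(1) gives $\kappa\bQ_b(A)=\lim_n\sqrt n\,\Q(A\cap\cE_n(b))$. Take $A=\cG_{k,m}^c$ and let $m\to\infty$ to obtain the third bound. The argument applies equally to $-S$.
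\end{proof}

\begin{proof}[Proof of Lemma \ref{l:two}]
For \eqref{e:two1}, split the walk after time $k$ in three, at times $n_1$ and $\lfloor3n/4\rfloor$, and use $1+x\le Ch(x)$. The same splitting and Lemma \ref{l:walk} bound $\Q(\cT'\setminus\cG_{k,n_1})$. Splitting at times $\lfloor n/4\rfloor$ and $n_1$ bounds $\Q(\cT'\setminus\widehat\cG_{l,n_2})$. This gives \eqref{e:two2}.

For \eqref{e:two3}, write $S_n=S_{n_1}-\widehat S_{n_2}$, and condition on $\F_k$ and on the last $n_2$ layers. On $\cE_k(b)$, Theorem A(1) and (3) show that the conditional mean of $\Psi(S_n-v_n)\one_{\{|S_n-v_n|\le R\}}\one_{\cE_{n_1}(b)}$ is
\[
\frac{\kappa\,h(b+S_k)}{\sigma n_1}\Bigl(\psi\Bigl(\frac{\widehat S_{n_2}}{\sigma\sqrt{n_2}}\Bigr)\int_{-R}^R\Psi(s)\,\dd s+o(1)\Bigr).
\]
Here we used $v_n=o(\sqrt n)$. The error is uniform in the last $n_2$ layers, because the bound on the total variation allows $\Psi$ to be approximated from above and below by step functions on a fixed fine partition.

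Multiply by $\one_{\widehat\cE_{n_2}(L)}$ and integrate over these layers, conditioning first on $\widehat Y_0,\dots,\widehat Y_{p-1}$. By Theorem A(1) and (2), for every bounded function $F$ of these $p$ layers,
\[
\sqrt{n_2}\,\Q\Bigl[F\,\psi\Bigl(\frac{\widehat S_{n_2}}{\sigma\sqrt{n_2}}\Bigr);\widehat\cE_{n_2}(L)\Bigr]\to\kappa\,\widehat\bQ_L[F]\int\psi^2.
\]
This proves \eqref{e:two3} almost surely, with $c_0=2^{3/2}\kappa^2\sigma^{-1}\int\psi^2$. Convergence in $L^1(\Q)$ follows from \eqref{e:two1}. In the lattice case one uses the lattice form of Theorem A(3), and the integral becomes a finite sum.
\end{proof}

\end{document}
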